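\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\im}{\operatorname{Im}}

\title[The critical scaling limit at the Schmid transition]{The critical scaling limit of a quantum particle coupled to an Ohmic scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quantum particle in a periodic potential, linearly coupled to an Ohmic scalar field, is predicted to have a localization transition at coupling $\alpha=1$, and to be described there by a one-parameter family of conformal field theories. We prove that the scaling limit at $\alpha=1$ exists and is given by this family. For every bounded periodic potential, of any depth, the rescaled path converges to a M\"obius invariant field with characteristic functional $\det(1-\mu\mathsf H^*\mathsf H)$. Here $\mathsf H$ is a Hankel operator, and the mobility $\mu$ is strictly positive and possibly random. For the cosine potential, $\mu$ is a number in $(0,1)$ that varies with the depth, and the limit is not Gaussian. The inverse-square discrete Gaussian chain at $\beta=1$ has a non-Gaussian limit in the same family. We write the path measure as a mixture of determinantal processes and show that the logarithm of the conditional mobility is superharmonic.
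\end{abstract}

\maketitle

\section{Introduction and Results}

A quantized field can localize a particle that would spread out on its own. Betz, Schmidt and Sellke \cite{BSS} proved this for a shallow well and strong linear coupling to a scalar field. In terms of path measures, they found a localization transition for Brownian motion with an external potential and an attractive pair potential. Their argument works deep in the localized phase. It leaves open how the particle behaves at a transition of this kind.

There is one model for which this question has a precise conjectured answer. It has a periodic potential and an Ohmic field \cite{CL}, and it describes a resistively shunted Josephson junction. Its Hamiltonian is
\[
H=-\tfrac12\partial_x^2+\delta U(x)+\int_0^\infty\omega\,\big(a_\omega-\sqrt\alpha\,g(\omega)x\big)^\dagger\big(a_\omega-\sqrt\alpha\,g(\omega)x\big)\,d\omega ,
\]
where $g(\omega)^2=\varphi(\omega)/(2\pi^2\omega)$ and $\varphi$ is a cutoff with $\varphi(0)=1$. Schmid \cite{Sch} and Bulgadaev \cite{Bu} predicted a localization transition, which is expected to lie at $\alpha=1$ for all $\delta>0$. At $\alpha=1$ the potential should be \emph{exactly marginal}. This means that at large scales it neither disappears nor traps the particle, and that it leaves behind a conformal field theory whose parameter depends on $\delta$ \cite{GHM,FZw,CKLM,PT}. We prove this prediction, with no smallness assumption on $\delta$ or $1/\delta$.

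Integrating out the field gives the path measure
\begin{equation}\label{path}
\hat\PP_{T}(dx)\propto\exp\Big(-\delta\int_{-T}^TU(x_t)\,dt-\frac{\alpha}{8\pi^2}\iint_{\R^2}J(t-s)(x_t-x_s)^2\,dt\,ds\Big)\PP_T(dx),
\end{equation}
with $J(t)=\int_0^\infty\omega\varphi(\omega)e^{-\omega|t|}d\omega$. Here $T\in\mathbb N$, and $\PP_T$ is the Brownian bridge from $0$ to $0$ on $[-T,T]$, extended by zero. We work only with \eqref{path}, under the following assumptions.
\begin{enumerate}[label=\textbf{(A.\arabic*)}]
\item $U$ is bounded, measurable and $2\pi$-periodic.
\item $\alpha=1$, and $J$ is even, bounded and nonnegative, with $\int_1^\infty|t^2J(t)-1|\,dt<\infty$.
\end{enumerate}
Our second theorem uses a sign condition in addition.
\begin{enumerate}[label=\textbf{(B)}]
\item $U(x)=-\sum_{n\ge1}v_n\cos nx$, with $v_n\ge0$, $v_1>0$ and $\sum v_n<\infty$.
\end{enumerate}

\begin{example}
Schmid's model is $U=-\cos$. Sharp and Gaussian cutoffs satisfy (A.2). Other particle masses are obtained by rescaling time. The proofs also cover $J(t)=t^{-2}$, if the Gaussian part of \eqref{path} is defined by its Cameron--Martin norm \eqref{form}.
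\end{example}

A \emph{state} is a weak limit point, as $T\to\infty$, of the law of $(x_{\tau+t}-x_\tau)_{t\in\R}$, where $\tau$ is independent of $x$ and uniform on $[-T,T]$. Let $\cJ$ be the $\sigma$-field of events invariant under time shifts. For real $f\in C_c^\infty(\R)$ with $\int f=0$, put
\[
X_L(f)=\int x_{Lt}f(t)\,dt,\qquad u_f(t)=2\pi\int_{-\infty}^tf,\qquad I(f)=\int\frac{|\hat f(\omega)|^2}{|\omega|}\,d\omega ,
\]
where $\hat f(\omega)=\int e^{-i\omega t}f(t)dt$. Equivalently, $I(f)=-2\iint\log|t-s|f(t)f(s)\,dt\,ds$. For $\delta=0$, the limit of $X_L(f)$ is Gaussian with variance $I(f)$.

Let $\Pi_+$ be the projection of $L^2(\R)$ onto the Hardy space of the upper half plane $\HH$, and let $\Pi_-=1-\Pi_+$. Let $\cU$ be the space of real smooth functions on the circle $\R\cup\{\infty\}$. For $u\in\cU$, the Hankel operator $\mathsf H_u=\Pi_-e^{iu}\Pi_+$ is Hilbert--Schmidt, and we define
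\begin{equation}\label{F}
F_\mu(u)=\det\big(1-\mu\,\mathsf H_u^*\mathsf H_u\big),\qquad0\le\mu\le1 .
\end{equation}
Computing the Hilbert--Schmidt norm gives
\begin{equation}\label{second}
F_\mu(cu_f)=1-\tfrac12c^2\mu I(f)+o(c^2)\qquad(c\to0).
\end{equation}

\begin{theorem}\label{main}
Assume (A.1) and (A.2), and let $\delta\ge0$. States exist. For every state there is a $\cJ$-measurable $\mu\in(0,1]$ such that, for all $f$ as above,
\[
\lim_{L\to\infty}\E\big[e^{iX_L(f)}\,\big|\,\cJ\big]=F_\mu(u_f)\qquad\text{in }L^2 .
\]
As $\delta\to0$ we have $\mu\to1$ in probability, for any choice of states.
\end{theorem}

\begin{theorem}\label{cosine}
Assume (A.1), (A.2) and (B), and let $\delta>0$. The increments under $\hat\PP_T$ converge in law to the unique state, which is ergodic. In this state $X_L(f)$ converges, in law and with all moments, to a variable $X(f)$ with $\E e^{iX(f)}=F_{\mu(\delta)}(u_f)$. The function $\delta\mapsto\mu(\delta)$ is nonincreasing, tends to $1$ as $\delta\to0$, and satisfies
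\[
0<\mu(\delta)<1\qquad\text{for every }\delta>0 .
\]
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item By \eqref{second}, $\mu$ is the ratio of the limiting variance to the free one. This ratio is the mobility. Since $X_L(f)$ is linear in $f$, the convergence holds jointly for finitely many $f$.
\item The limit is M\"obius invariant. Indeed, $PSL_2(\R)$ acts unitarily on $L^2(\R)$ and commutes with $\Pi_\pm$, so $F_\mu(u\circ\gamma)=F_\mu(u)$.
\item The limit is not Gaussian if $0<\mu<1$. The case $\delta=0$ gives $F_1(u_f)=e^{-I(f)/2}$. Since $1-\mu\lambda>(1-\lambda)^\mu$ for $0<\lambda<1$, we get $F_\mu(u_f)>e^{-\mu I(f)/2}$ for $f\ne0$.
\item Let $f$ be the difference of the Poisson kernels at $z,w\in\HH$. The computation in Section~\ref{tech} gives $F_\mu(u_f)=1-\mu|z-w|^2/|z-\bar w|^2$.
\item Theorem~\ref{cosine} produces infinitely many different limits. We do not prove that $\mu(\delta)$ is continuous, or that it tends to $0$ as $\delta\to\infty$. Without (B), we do not prove uniqueness of the state.
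\end{enumerate}
\end{remark}

The same fields arise on the lattice. The discrete Gaussian chain is the measure on heights $n:\Z\to\Z$, vanishing outside $(-T,T)$, with weight $\exp(-\beta\sum_{i<j}J(j-i)(n_i-n_j)^2)$.

\begin{proposition}\label{dg}
Let $\beta=1$, $J\ge0$ and $\sum_{r\ge1}|r^2J(r)-1|<\infty$, for example $J(r)=r^{-2}$. The increments of the chain converge in law as $T\to\infty$. In this limit, with $x_t=2\pi n_{\lfloor t\rfloor}$, we have $\E e^{iX_L(f)}\to F_\mu(u_f)$ for a number $\mu\in(0,1)$.
\end{proposition}

We now summarize the proof. Let $k_j\in\Z$ be the signed number of wells that the path crosses during $[j,j+1]$. These kinks form a gas with logarithmic interaction. We reveal enough information to leave two possible values for each $k_j$, and we remove the short-range part of the interaction by a Gaussian convolution. At $\alpha=1$, the remaining weight is a squared Vandermonde determinant in a random external field. The conditional mobility at time $t$ and scale $y$ is a function $m(t+iy)\le1$, and $\log m$ turns out to be superharmonic. Its mean therefore increases with the scale. This excludes a drift towards $\mu=0$. It also forces convergence, and it identifies the limit.

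The result that carries this argument is about integer gases. Let $\Lambda\subset\Z$ be a finite interval. Call $k\in\R^\Lambda$ \emph{neutral} if $\sum k_j=0$, and write
\[
\bar k=\sum_jk_j1_{[j,j+1)},\qquad k(u)=\sum_jk_ju(j),\qquad u_L=u(\cdot/L).
\]
A random neutral $k\in\Z^\Lambda$ is \emph{$M$-admissible} if there are a $\sigma$-field $\cE$ and $\cE$-measurable vectors $a\in\Z^\Lambda$, $s\in\R^\Lambda$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\sigma=k-a$ is uniformly distributed on $\{0,1\}^\Lambda$;
\item given $\cE$, the law of $k$ on the neutral vectors in $a+\{0,1\}^\Lambda$ is $W(k)/Z$, where
\[
W(k)=e^{s\cdot k}\prod_{j<l}|j-l|^{2k_jk_l};
\]
\item $\E[I(\bar k)+|s|^2]\le M|\Lambda|$, where $|s|$ is the Euclidean norm.
\end{enumerate}
We view $k$ as a signed measure on $\R$. The symbol $\bar\E$ denotes expectation after moving the origin to an independent uniform point of $\Lambda+[0,1)$.

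\begin{theorem}\label{gas}
Consider a sequence of $M$-admissible gases with $|\Lambda|\to\infty$. Suppose that, seen from a uniform origin, they converge in law to $k$. Then there is a translation invariant function $\mu\in(0,1]$ of $k$ such that $\E[e^{ik(u_L)}|\cJ]\to F_\mu(u)$ in $L^2$ for every real $u\in C_c^\infty(\R)$.
\end{theorem}

Section~\ref{other} discusses earlier work. Section~\ref{proofs} proves the results above, using an algebraic statement whose proof is in Section~\ref{tech}. The appendices contain two known tools.

\section{Other approaches to the critical point}\label{other}

\subsection{Conformal field theory}
Guinea, Hakim and Muramatsu \cite{GHM} and Fisher and Zwerger \cite{FZw} analysed the transition by renormalization and duality. Callan, Klebanov, Ludwig and Maldacena \cite{CKLM}, and Polchinski and Thorlacius \cite{PT}, solved the formal continuum theory at $\alpha=1$ by current algebra and by free fermions. The family of limits is theirs. What we prove is that the microscopic model converges to it.

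The picture has been disputed in recent years \cite{Mur,MSOA}, and a Berezinskii--Kosterlitz--Thouless scenario has been proposed \cite{Cap}. Paris et al.\ \cite{P1} defend the line of fixed points. They take the emergence of the conformal theory at low energy as an input and test it numerically; see also \cite{P2}.

\subsection{Rigorous results for inverse-square interactions}
The Gaussian correlation inequality, as used in \cite{BSS}, needs a quasi-convex potential and does not apply to a periodic one. For the discrete Gaussian chain, Fr\"ohlich and Zegarlinski \cite{FZ} proved localization for large $\beta$. Garban \cite{Ga} proved a Gaussian scaling limit for small $\beta$ and particular couplings; see also \cite{CDL}. The closest rigorous result at the critical point is due to Kjaer and Hilhorst \cite{KH}. They computed the variance of the periodic chain with $J(r)=(r^2-\frac14)^{-1}$ at $\beta=1$ by self-duality. This concerns one coupling and does not identify a limit law. Lacoin, Rhodes and Vargas \cite{LRV} constructed the boundary sine-Gordon model in finite volume, in the range that corresponds to $\alpha>1$.

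\subsection{Solvable log-gases}
Gaudin \cite{Gau} solved a two-component lattice gas with exactly logarithmic interaction at this temperature. We use instead the formulas for ratios of characteristic polynomials from \cite{SF,BDS,BS,BOS}. The equation for $\Delta\ell_\pm$ below is a form of the classical Toda equation for such averages. The decoupling in Lemma~\ref{mix} is the Hubbard--Stratonovich transformation with a shifted diagonal, as used for Ising spins in \cite{BB}. To our knowledge, the reduction of \eqref{path} to these ensembles and the resulting monotonicity in the scale are new.

\section{Proof of Main Results}\label{proofs}

\subsection{Notation and the determinantal structure}
Fix an admissible gas and condition on $\cE$. Write $z=t+iy$ and
\[
V_k(z)=\prod_j(z-j)^{k_j},\qquad E(z)=\sum_j\frac{k_j}{z-j},\qquad G(z,w)=\E\Big[\frac{V_k(z)}{V_k(w)}\,\Big|\,\cE\Big].
\]
For $z\in\HH$ define $\ell_\pm$ and $m$ by
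\begin{equation}\label{ell}
e^{\ell_\pm(z)}=\frac{2y}{Z}\sum_{k':\ \sum_jk'_j=\mp1}W(k')\,|V_{k'}(z)|^{\pm2},\qquad m=e^{\ell_++\ell_-},
\end{equation}
where $k'$ runs over $a+\{0,1\}^\Lambda$. Both sums are nonempty unless $\sigma$ is constant. That event belongs to $\cE$ and has probability $2^{1-|\Lambda|}$. On it we set $\ell_\pm=0$, and we disregard it from now on.

\begin{proposition}\label{struct}
For distinct nonreal points,
\begin{equation}\label{det}
\E\Big[\prod_{i=1}^N\frac{V_k(z_i)}{V_k(w_i)}\,\Big|\,\cE\Big]=\det\Big[\frac{G(z_i,w_j)}{z_i-w_j}\Big]\Big/\det\Big[\frac1{z_i-w_j}\Big].
\end{equation}
There are real rational functions $\Phi,\Psi,p,q$, holomorphic on $\HH$, such that
\begin{equation}\label{rep}
\begin{gathered}
G(z,w)=\Phi(z)\Psi(w)\big(p(z)-q(w)\big),\\
e^{\ell_+}=2|\Phi|^2\im p,\qquad e^{\ell_-}=-2|\Psi|^2\im q .
\end{gathered}
\end{equation}
Moreover, on $\HH$,
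\begin{gather}
-y^{-2}\le\Delta\ell_\pm\le0,\qquad\big|\partial_z\ell_\pm\mp\E[E|\cE]\big|\le2/y,\label{lap}\\
m(z)=1-|G(z,\bar z)|^2=4y^2\operatorname{Var}(E(z)|\cE)\le1 .\label{mob}
\end{gather}
\end{proposition}

\begin{proof}
Put $\varpi_j=e^{s_j}\prod_{l\ne j}|j-l|^{2a_l}$. Then
\[
W(a+\sigma)=W(a)\prod_j\varpi_j^{\sigma_j}\prod_{j<l}|j-l|^{2\sigma_j\sigma_l}.
\]
So $\sigma$ is an orthogonal polynomial ensemble with $n=-\sum a_j$ particles, and $V_k/V_a$ is its characteristic polynomial. Theorem~\ref{op} gives \eqref{det}, since the factors $V_a$ can be absorbed into rows and columns. In the notation of that theorem, \eqref{rep} holds with
\[
\Phi=\frac{V_a\pi_{n-1}}{h_{n-1}},\quad p=\frac{h_{n-1}\pi_n}{\pi_{n-1}},\quad\Psi=\frac{c_{n-1}}{h_{n-1}V_a},\quad q=\frac{h_{n-1}c_n}{c_{n-1}} .
\]
Because the sums \eqref{ell} are positive, $\pi_{n-1}$ and $c_{n-1}$ have no zeros in $\HH$, and $p$ and $-q$ map $\HH$ to itself. By the Schwarz--Pick lemma, $|p'|\le\im p/y$ and $|q'|\le|\im q|/y$. The bound on the Laplacians now follows from
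\begin{equation}\label{toda}
\Delta\ell_+=-\frac{|p'|^2}{(\im p)^2},\qquad\Delta\ell_-=-\frac{|q'|^2}{(\im q)^2}.
\end{equation}
Since $G(z,z)=1$, we have $\Phi\Psi(p-q)=1$. Differentiating $G$ on the diagonal gives
\[
\E[E|\cE]=\frac{\Phi'}{\Phi}+\frac{p'}{p-q}=-\frac{\Psi'}{\Psi}+\frac{q'}{p-q}.
\]
Compare this with $\partial_z\ell_+=\Phi'/\Phi+p'/(2i\im p)$ and its analogue for $\ell_-$. As $|p-q|\ge\im p+|\im q|$, we obtain \eqref{lap}. Next,
\[
m=\frac{4\im p\,|\im q|}{|p-q|^2}=1-\frac{|p-\bar q|^2}{|p-q|^2}=1-|G(z,\bar z)|^2 .
\]
Finally, differentiating \eqref{det} for $N=2$ shows that the bilinear conditional covariance of $E(z)$ and $E(w)$ is $(G(z,w)G(w,z)-1)/(z-w)^2$. Take $w=\bar z$.
\end{proof}

Call $u\in\cU$ \emph{rational} if, for distinct points $z_1,\dots,z_N,w_1,\dots,w_N\in\HH$,
\begin{equation}\label{rat}
e^{iu(t)}=\prod_{i=1}^N\frac{(t-z_i)(t-\bar w_i)}{(t-\bar z_i)(t-w_i)} .
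\end{equation}
The following statement is proved in Section~\ref{tech}.

\begin{proposition}\label{rigid}
The rational functions are dense in $\cU$ modulo constants, for the $C^3$ norm of the circle. For each rational $u$ and $\epsilon>0$, there are a compact $K\subset\HH$ and $\eta>0$ with the following property. For any gas, any choice of origin and any $L>0$, if both $\ell_+$ and $\ell_-$ oscillate by at most $\eta$ on $LK$, then
\[
\big|\E[e^{ik(u_L)}|\cE]-F_{m(iL)}(u)\big|\le\epsilon .
\]
\end{proposition}

\subsection{A preliminary bound at the microscopic scale}

\begin{lemma}\label{apriori}
There is $C=C(M)$ such that, for every $M$-admissible gas and all $z\in\HH$,
\[
\bar\E|E(z)|^2\le\frac Cy,\qquad\bar\E|\nabla\ell_\pm(z)|^2\le\frac Cy+\frac C{y^2},\qquad\bar\E|\ell_\pm(i)|^{3/2}\le C .
\]
\end{lemma}

\begin{proof}
Let $\hat k(\omega)=\sum k_je^{-ij\omega}$. Plancherel's theorem and periodicity give
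\[
\int_\R|E(t+iy)|^2dt=2\pi\int_0^\infty e^{-2y\omega}|\hat k|^2d\omega\le\frac Cy\int_{-\pi}^\pi\frac{|\hat k|^2}{|\omega|}\,d\omega\le\frac CyI(\bar k).
\]
This proves the first bound, and \eqref{lap} gives the second. We also have $|k|^2\le CI(\bar k)$.

For the third bound, put $b_j=s_j-\sum_{l\ne j}k_l\log(1+|j-l|^{-2})$, so that $\E|b|^2\le C|\Lambda|$. Let $e_j$ be the $j$th unit vector. In \eqref{ell} at $z=j+i$, keep only the terms $k'=k\mp e_j$ with $k$ neutral in $a+\{0,1\}^\Lambda$. This gives
\[
e^{\ell_+(j+i)}\ge2\,\E[\sigma_je^{-b_j}|\cE],\qquad e^{\ell_-(j+i)}\ge2\,\E[(1-\sigma_j)e^{b_j}|\cE].
\]
Hence $Y_j=\sigma_je^{-b_j-\ell_+(j+i)}$ has mean at most $1/2$. Set $N_j=\sigma_j\max(0,-\ell_+(j+i))$. Then $N_j\le|b_j|+\log^+Y_j$, so $\E\sum_jN_j^2\le C|\Lambda|$.

Let $\tau$ be the uniform origin, and let $d$ be its distance to the nearest site with $\sigma_j=1$. On the event $r-1<d\le r$,
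\[
\max(0,-\ell_+(\tau+i))\le\sum_{|j-\tau|\le r}N_j+\int_{\tau-r}^{\tau+r}|\nabla\ell_+(t+i)|\,dt .
\]
The right side has $L^2$ norm at most $Cr$. By (i), the event has probability at most $C2^{-r}$. H\"older's inequality bounds the $L^{3/2}$ norm of the left side by $C\sum_rr2^{-r/6}$. The negative part of $\ell_-$ is treated in the same way. The positive parts are then controlled by $\ell_++\ell_-\le0$.
\end{proof}

\subsection{Proof of Theorem \ref{gas}}\label{gasproof}
Write $\bar\E_n$ for expectations along the sequence. By Lemma~\ref{apriori}, the variables $\ell_\pm(z)$ are bounded in $L^{3/2}$, locally uniformly in $z$. By \eqref{lap} and interior estimates,
\begin{equation}\label{interior}
y|\nabla\ell_\pm(z)|\le C+Cy^{-2}\int_{|z'-z|<y/2}|\ell_\pm(z')|\,d^2z' .
\end{equation}
So $\ell_\pm$ are tight in $C(\HH)$. Pass to a subsequence along which $(k,\ell_+,\ell_-)$ converges in law. First moments of $\ell_\pm$ then converge too. The limit is stationary under real translations. In the limit, $\ell_\pm$ are superharmonic, their sum is nonpositive, and $\E|\ell_\pm(t+iy)|\le C\sqrt y$ for $y\ge1$.

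\smallskip\noindent\emph{Step 1: monotonicity in the scale.} Let $\ell$ be either function, and let $1\le y_0<y<Y$. Apply the minimum principle on $[-R,R]\times[y_0,Y]$ at the point $iy$. The vertical sides contribute $o(1)$ in $L^1$ as $R\to\infty$. The top has harmonic measure at most $y/Y$, so it contributes $O(Y^{-1/2})$. Let $R\to\infty$ and then $Y\to\infty$. With $P_y$ the Poisson kernel, we find
\begin{equation}\label{poisson}
\ell(iy)\ge\int P_{y-y_0}(t)\,\ell(t+iy_0)\,dt\qquad\text{a.s.}
\end{equation}
Thus $\E\ell_+(iy)$ and $\E\ell_-(iy)$ are nondecreasing in $y$. Their sum is nonpositive, so both have finite limits.

The $L^1$ distance between the two sides of \eqref{poisson} is $\E\ell(iy)-\E\ell(iy_0)$. For large $y_0$ this is small, uniformly in $y$. For fixed $y_0$, the right side converges in $L^1$ to an invariant variable as $y\to\infty$, by the ergodic theorem. Therefore $\ell_\pm(iy)$ converge in $L^1$ to invariant variables $\ell_\pm^\infty$. Define $\mu=e^{\ell_+^\infty+\ell_-^\infty}\in(0,1]$. Then
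\begin{equation}\label{mono}
\E\log m(iy)\uparrow\E\log\mu\qquad(y\to\infty).
\end{equation}
By stationarity and the bound on the Laplacian, $\ell_\pm(Lz)\to\ell_\pm^\infty$ in probability, locally uniformly in $z\in\HH$. Proposition~\ref{rigid} now gives, for rational $u$,
\begin{equation}\label{quenched}
\lim_{L\to\infty}\limsup_n\bar\E_n\big|\E[e^{ik(u_L)}|\cE]-F_{m(iL)}(u)\big|=0 .
\end{equation}

\smallskip\noindent\emph{Step 2: general test functions.} Step 1 shows that $\sup_{y\ge1}\E|\ell_+(iy)|<\infty$. For $y\ge2$, combine this with \eqref{interior}, \eqref{lap} and \eqref{mob}. For $y<2$, use Lemma~\ref{apriori}. We obtain
\begin{equation}\label{field}
\sup_{z\in\HH}\ \limsup_n\bar\E_n\big[y|E(z)|\big]<\infty .
\end{equation}
Write $u\in\cU$ as a constant plus $2\operatorname{Re}h$, with $h$ holomorphic in $\HH$ and vanishing at infinity. The Cayley transform gives $|h''(z)|\le C\|u\|_{C^3}|z+i|^{-3}$. A Fourier transform in $t$ gives
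\[
h(t')=\frac{2i}\pi\int_\HH\frac{y\,h''(z)}{\bar z-t'}\,d^2z\qquad(t'\in\R).
\]
By neutrality it follows that
\[
|k(u_L)|\le\frac4\pi\int_\HH y|E(z)|\,L^{-2}|h''(z/L)|\,d^2z .
\]
The bound $\bar\E_n[y|E(z)|]\le C\sqrt y$ provides an integrable majorant. By \eqref{field} and Fatou's lemma, $\limsup_n\bar\E_n|k(u_L)|\le C\|u\|_{C^3}$, uniformly in $L$. Also $F_\mu(u)$ is continuous in this norm, uniformly in $\mu$. By density, \eqref{quenched} holds for all $u\in\cU$.

\smallskip\noindent\emph{Step 3: conditioning on $\cJ$.} Let $u\in C_c^\infty(\R)$, and let $\psi$ be continuous on $[0,1]$. Since $m(iL)\to\mu$ in probability, \eqref{quenched} implies
\begin{equation}\label{joint}
\E[\psi(\mu)e^{ik(u_L)}]\to\E[\psi(\mu)F_\mu(u)] .
\end{equation}
Complex conjugation shows that $F_\mu(-u)=F_\mu(u)$ a.s.

Let $u^r=u(\cdot-r)$. For large $r$ we have $\mathsf H_{u-u^r}=\mathsf H_u+\mathsf H_{-u^r}$. The second term is a translate of a fixed Hilbert--Schmidt operator. So its range and the range of its adjoint become orthogonal to those of the first term, and $F_\mu(u-u^r)\to F_\mu(u)^2$ as $r\to\infty$. Expanding the square and using \eqref{joint}, we get
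\[
\lim_{N\to\infty}\lim_{L\to\infty}\E\Big|\frac1N\sum_{r=1}^Ne^{ik((u^r)_L)}-F_\mu(u)\Big|^2=0 .
\]
Now average over all translations. This is a contraction in $L^2$ that fixes $\mu$, and it turns the first term into $\E[e^{ik(u_L)}|\cJ]$. The claimed convergence follows. It also shows that $F_\mu(u)$, and hence $\mu$, is a function of $k$. \qed

\subsection{Proof of Theorem \ref{main}}
We first give a criterion for admissibility.

\begin{lemma}\label{mix}
Let $k\in\Z^\Lambda$ be random and neutral. Suppose that its conditional law given a $\sigma$-field $\mathcal F$ is proportional to
\[
\exp\big(-\tfrac12I(\bar k)-\tfrac12k\cdot Rk-\eta\cdot k\big)\prod_jw_j(k_j).
\]
Here $R$ is a deterministic symmetric matrix with $\|R\|\le M_0$, while $\eta$ and $w_j>0$ are $\mathcal F$-measurable. Suppose also that
\[
\E\Big[I(\bar k)+|\eta|^2+\sum_{j,\pm}\log^2\frac{w_j(k_j\pm1)}{w_j(k_j)}\Big]\le M_0|\Lambda| .
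\]
Then, on an enlarged probability space, $k$ is $M$-admissible with $M=M(M_0)$.
\end{lemma}

\begin{proof}
The average of $\log|t-t'|$ over the cells $j\neq l$ is $\log|j-l|+O(|j-l|^{-2})$. Hence, on neutral vectors,
\[
I(\bar k)+k\cdot Rk=-2\sum_{j\ne l}k_jk_l\log|j-l|+k\cdot R'k,\qquad\|R'\|\le M_0+C .
\]
Let $\kappa=\|R'\|+1$ and $S=\kappa-R'$. Take a uniform $\sigma\in\{0,1\}^\Lambda$ and a standard Gaussian vector $\zeta$, independent of each other and of everything else. Set
\[
a=k-\sigma,\qquad\xi=Sk+S^{1/2}\zeta,
\]
and let $\cE$ be generated by $\mathcal F$, $a$ and $\xi$. As a function of $k$, the density of $\xi$ is proportional to $e^{\xi\cdot k-k\cdot Sk/2}$. By Bayes' formula, $R'$ is therefore replaced by $\kappa$ in the conditional law given $\cE$. Every function of $k_j\in\{a_j,a_j+1\}$ is affine. So (ii) holds with
\[
s_j=\xi_j-\eta_j-\kappa(a_j+\tfrac12)+\log\frac{w_j(a_j+1)}{w_j(a_j)},
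\]
and (iii) follows from the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\delta=0$, the measure \eqref{path} is Gaussian. Its squared Cameron--Martin norm on $H_0^1(-T,T)$ is
\begin{equation}\label{form}
\cA(x)=\int A(\omega)|\hat x(\omega)|^2\frac{d\omega}{2\pi},\qquad A(\omega)=\omega^2+B(\omega),
\end{equation}
where $B(\omega)=\frac1{2\pi^2}\int J(t)(1-\cos\omega t)\,dt$. By (A.2),
\begin{equation}\label{symbol}
0\le B\le C|\omega|,\qquad\Big|B-\frac{|\omega|}{2\pi}\Big|\le C\omega^2,\qquad A\ge c|\omega| .
\end{equation}
The relative entropy of $\hat\PP_T$ with respect to this Gaussian measure is at most $4T\delta\|U\|_\infty$. Talagrand's inequality \cite{Ta,FU} bounds the quadratic transport cost in the Cameron--Martin norm by twice the relative entropy. So $x$ can be coupled to a Gaussian path $x^0$ with
\begin{equation}\label{tal}
\E\,\cA(x-x^0)\le8T\delta\|U\|_\infty .
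\end{equation}
The covariance of $x^0$ is dominated by that of the Brownian bridge. With \eqref{tal} this gives tightness, so states exist.

For neutral $k\in\Z^\Lambda$, with $\Lambda=[-T,T)\cap\Z$, let $\phi_k(t)=2\pi\int_{-\infty}^t\bar k$. There is a unique decomposition $x=\phi_k+r$ with $r_j\in[-\pi,\pi)$ at all integers $j$. By the Cameron--Martin formula, the law of $k$ given $r$ is proportional to
\[
e^{-\frac12\cA(\phi_k)-\cA(r,\phi_k)}\prod_jw_j(k_j),\qquad\log w_j(l)=-\delta\int_0^1U(r_{j+t}+2\pi lt)\,dt .
\]
Periodicity of $U$ was used here. Since $2\pi A/\omega^2=|\omega|^{-1}+O(1)$, we have $\cA(\phi_k)=I(\bar k)+k\cdot Rk$ with $\|R\|\le C$. Further, $\cA(r,\phi_k)=\eta\cdot k$ with
\[
\eta_j=2\pi(r_{j+1}-r_j)+2\pi\int_j^{j+1}Dr ,
\]
where $D$ is the bounded Fourier multiplier $iB(\omega)/\omega$. Thus $|\eta|^2\le C(T+\|r\|_2^2)$.

Let $\tilde x$ be the linear interpolation of $x$ between integers. The quadratic form $\mathcal N(x)=\cA(\tilde x)+\|x-\tilde x\|_2^2$ satisfies $\mathcal N\le C\cA$. Its Gaussian mean is at most $CT$: the first term has rank at most $2T$, and the second is bounded by comparison with the Brownian bridge. By \eqref{tal},
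\[
\E[I(\bar k)+\|r\|_2^2]\le C\,\E\,\mathcal N(x)+CT\le CT .
\]
Lemma~\ref{mix} shows that $k$ is $M$-admissible, with $M$ uniform in $T$ and in bounded $\delta$.

Put $r'_t=x_t-2\pi\sum_{j\le t}k_j$. Integration by parts gives
\[
X_L(f)=-k((u_f)_L)+\int r'_{Lt}f(t)\,dt .
\]
Given a state, pass to a joint limit of the increments of $x$, of $k$ and of $r'$. In this limit $r'$ is stationary and square integrable. Since $\int f=0$, the last term tends to zero in $L^2$, by the ergodic theorem. Theorem~\ref{gas} gives the asserted convergence. The convergence also shows that $\mu$ is a function of the increments of $x$.

Finally, let $\delta_n\to0$ and choose states. The joint laws of their increments with $(k,r',\ell_\pm)$ obey the same bounds for all $n$, so they have limit points. By a diagonal argument, each limit point is itself a limit of finite $M$-admissible systems, and everything above applies to it. By \eqref{tal}, its increments are those of the Gaussian state. So \eqref{second} gives $\mu=1$ a.s. for this limit point. Along the corresponding subsequence, \eqref{mono} yields
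\[
\liminf_n\E\log\mu_n\ge\lim_n\E\log m_n(iy)=\E\log m(iy).
\]
The right side tends to $0$ as $y\to\infty$. Hence $\mu_n\to1$ in probability.
\end{proof}

\subsection{Proof of Theorem \ref{cosine} and Proposition \ref{dg}}

\begin{proof}[Proof of Theorem \ref{cosine}]
For a finite signed measure $g$, write $x(g)=\int x\,dg$. Let $Q_T(g)$ be its variance at $\delta=0$. Then $Q_T(g)\le Q_\infty(g):=\int|\hat g|^2\frac{d\omega}{2\pi A}$.

Under (B), expanding the exponential gives $e^{-\delta\int U(x_t)dt}=\int e^{-ix(\rho)}\lambda(d\rho)$. Here $\lambda$ is a multiple of the law of a Poisson sum of point charges, in which the charges $\pm n$ each have intensity $\delta v_n/2$. Therefore
\begin{equation}\label{coulomb}
\hat\E_Te^{ix(g)}=\frac{\int e^{-Q_T(\rho-g)/2}\lambda(d\rho)}{\int e^{-Q_T(\rho)/2}\lambda(d\rho)},\qquad\hat\E_Te^{x(g)}\le e^{Q_\infty(g)/2}.
\end{equation}
The inequality follows from the same Gaussian integration, on bounding a phase by $1$.

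\smallskip\noindent\emph{The state.} The Gaussian covariance increases when the time interval grows. By Lemma~\ref{ginibre}, the characteristic function in \eqref{coulomb} then decreases. So the increments converge to the same limit along all exhausting sequences of intervals. This limit is stationary and is the only state.

Let $g$ have compact support and total mass zero, and let $g^t$ be its translate by $t$. Pinning $x$ to zero outside $[-R,R]\cup[t-R,t+R]$ increases $\E e^{ix(g-g^t)}$, again by Lemma~\ref{ginibre}. As $t\to\infty$, the interaction between the two intervals vanishes. Letting $R\to\infty$ afterwards, we obtain
\[
\limsup_{t\to\infty}\E e^{ix(g-g^t)}\le(\E e^{ix(g)})^2 .
\]
The Ces\`aro limit of $\E e^{ix(g-g^t)}$ is $\E|\E[e^{ix(g)}|\cJ]|^2$. So this conditional expectation is constant, and the state is ergodic.

Theorem~\ref{main} now applies with a number $\mu(\delta)>0$, and $\mu(0+)=1$. Moments converge by \eqref{coulomb}. To compare $\delta<\delta'$, write the gas for $\delta'$ as a sum $\rho_1+\rho_2$ of gases for $\delta$ and $\delta'-\delta$. Add $\kappa Q_T(\rho_2)$ to the quadratic form and let $\kappa\to\infty$. Lemma~\ref{ginibre} shows that characteristic functions increase with $\delta$. Hence $\mu$ is nonincreasing.

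\smallskip\noindent\emph{The bound $\mu<1$.} We apply Section~\ref{gasproof} a second time, now to the charges. Put $k_j=\rho([j,j+1))$, and write $\rho=\bar k+h_\rho'$ with $h_\rho$ compactly supported. On each cell, $h_\rho$ depends only on the charges in that cell. By \eqref{symbol},
\[
\frac1A\le\frac{2\pi}{|\omega|}+C,\qquad\frac{|\omega|+\omega^2}{A}\le C .
\]
So there is $M_1\ge1$ such that, for all neutral $g\in\R^\Lambda$,
\[
Q_T(\rho-\bar g)\le\cM(k-g)+M_1\|h_\rho\|_2^2,\qquad\cM(g):=I(\bar g)+M_1|g|^2 .
\]
The right side is infinite unless $k$ is neutral. Apply Lemma~\ref{ginibre} and integrate over the charges in each cell at fixed $k_j$. This gives
\begin{equation}\label{dual}
1\ge\hat\E_Te^{ix(\bar g)}\ge e^{-\cM(g)/2}\,\tilde\E e^{\cM(k,g)} .
\end{equation}
Here $\tilde\E$ refers to the neutral gas with weight $e^{-\cM(k)/2}\prod_jw(k_j)$, where
\[
w(l)=\int1_{\{\rho([0,1))=l\}}\,e^{-M_1\|h_\rho\|_2^2/2}\,\lambda_{[0,1)}(d\rho).
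\]
Keeping only configurations with $|l|$ unit charges gives $w(l)\ge(\delta v_1/2)^{|l|}e^{-M_1l^2/2}/|l|!$. Hence $|\log w(l)|\le C(1+l^2)$.

By \eqref{dual}, this gas is sub-Gaussian with respect to $\cM$. In particular,
\[
\tilde\E\cM(k)\le|\Lambda|,\qquad\tilde\E k_j^4\le C,\qquad\tilde\E(k\cdot e)^2\le|e|^2\quad(e\in\R^\Lambda).
\]
So it is admissible, by Lemma~\ref{mix}. Pass to a subsequence as in Section~\ref{gasproof}, and let $\tilde\mu>0$ be the resulting mobility. The second order term of \eqref{dual} is
\begin{equation}\label{sumrule}
\hat\E_Tx(\bar g)^2\le\cM(g)-\tilde\E\cM(k,g)^2 .
\end{equation}

Fix a test function $f\ne0$. Let $g_j$ be the integral of $L^{-1}f((\cdot-\tau)/L)$ over cell $j$, where $\tau$ is the uniform origin. The values of $\tau$ for which $g$ is not supported in $\Lambda$ are negligible as $T\to\infty$. The potential $v=-2\int\log|\cdot-s|f(s)\,ds$ belongs to $\cU$ and is not constant. Discretization gives $\cM(g)\to I(f)$ as $L\to\infty$, and
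\[
\cM(k,g)=k(v_L(\cdot-\tau))+k\cdot e,\qquad|e|=O(L^{-1/2}).
\]
Average \eqref{sumrule} over $\tau$, and let $T\to\infty$ and then $L\to\infty$. By \eqref{coulomb}, the discretization does not affect the limit of the left side, which is $\mu I(f)$. On the right use $\theta^2\ge2(1-\cos\theta)$ and \eqref{quenched}. We find
\[
\mu I(f)\le I(f)-2\,\E[1-F_{\tilde\mu}(v)]<I(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{dg}]
Define
\[
A(\theta)=\pi^{-2}\sum_{r\ge1}J(r)(1-\cos r\theta)=\frac{|\theta|}{2\pi}+O(\theta^2),\qquad|\theta|\le\pi .
\]
This function is positive for $\theta\ne0$. Poisson summation gives \eqref{coulomb} for the variables $2\pi n_j$. Now $\lambda$ is counting measure on integer vectors, and $Q_\infty(g)=\int_{-\pi}^\pi|\hat g|^2\frac{d\theta}{2\pi A}$.

The increments $k_j=n_{j+1}-n_j$ have weight $\exp(-\frac12I(\bar k)-\frac12k\cdot Rk)$ with $\|R\|\le C$. By \eqref{coulomb}, $\E I(\bar k)\le CT$. So Lemma~\ref{mix} and Theorem~\ref{gas} apply. Convergence and ergodicity of the increments, and the bound $\mu<1$, follow as in the previous proof, with $w\equiv1$ and no term $h_\rho$. By \eqref{coulomb}, moving the origin by less than one lattice unit changes $X_L(f)$ by $o(1)$ in $L^2$.
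\end{proof}

\section{Proof of Proposition \ref{rigid}}\label{tech}

\emph{Density.} Transfer $u$ to the unit circle, and write $u=2\operatorname{Re}h$ with $h$ holomorphic in the disc. Then $e^{iu}=\psi/\bar\psi$ for $\psi=e^{ih}$. The Taylor polynomials of $\psi$ converge in $C^3$ and eventually have no zeros in the closed disc. For such a polynomial, $\psi/\bar\psi$ has the form \eqref{rat} on the line, up to a constant factor, with all $z_i$ equal to $i$. A small perturbation makes the points distinct.

\smallskip\noindent\emph{The kernel.} The identities \eqref{det} and \eqref{rep} keep their form under real affine changes of $z$. It therefore suffices to consider a sequence with $L=1$ along which $\ell_\pm-\ell_\pm(i)\to0$ locally uniformly, and to show that the difference in the proposition tends to zero.

The functions $(p-\operatorname{Re}p(i))/\im p(i)$ map $\HH$ to itself and fix $i$, so they form a normal family. Since $\Delta\ell_+\to0$ in distributions, \eqref{toda} shows that every limit is constant. Thus $p-p(i)=o(\im p(i))$ locally uniformly. By \eqref{rep}, $|\Phi/\Phi(i)|\to1$, and hence $\Phi/\Phi(i)\to1$. The same holds for $q$ and $\Psi$.

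Recall that $|\Phi\Psi|\le(\im p+|\im q|)^{-1}$. With $\gamma=G(i,-i)$, we conclude that
\[
G(z,w)\to1,\qquad G(z,\bar w)-\gamma\to0\qquad(z,w\in\HH).
\]
By \eqref{mob}, $|\gamma|^2=1-m(i)$.

\smallskip\noindent\emph{The determinant.} For $u$ as in \eqref{rat},
\[
e^{ik(u)}=\prod_i\frac{V_k(z_i)V_k(\bar w_i)}{V_k(w_i)V_k(\bar z_i)} .
\]
Define the matrices
\[
\mathsf C_{jl}=\frac1{z_j-w_l},\qquad(\Gamma_z)_{jl}=\frac{i}{z_j-\bar z_l},\qquad(\Gamma_w)_{jl}=\frac{i}{w_l-\bar w_j}.
\]
The last two are positive definite Gram matrices. Up to $o(1)$, the numerator in \eqref{det} is
\[
\det\begin{pmatrix}\mathsf C&-i\gamma\Gamma_z\\ i\bar\gamma\Gamma_w&-\mathsf C^*\end{pmatrix}=(-1)^N\det\Gamma_z\,\det\big(|\gamma|^2\Gamma_w+\mathsf C^*\Gamma_z^{-1}\mathsf C\big).
\]
The denominator is the same expression with $\gamma=1$. With $\Gamma=\Gamma_w+\mathsf C^*\Gamma_z^{-1}\mathsf C$, the ratio is
\begin{equation}\label{finite}
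\det\big(1-m(i)\,\Gamma^{-1}\Gamma_w\big)+o(1).
\end{equation}

It remains to recognize $F_{m(i)}(u)$. The operator $\mathsf H_u$ vanishes on the Hardy functions that have zeros at all $w_j$. Their orthogonal complement in the Hardy space is $\mathcal K=\operatorname{span}\{(t-\bar w_j)^{-1}\}$. Multiplication by $e^{iu}$ maps $\mathcal K$ isometrically onto the space of functions
\[
\psi(t)=\sum_j\frac{c_j}{t-w_j}+\sum_j\frac{d_j}{t-\bar z_j}
\]
that vanish at $z_1,\dots,z_N$. This condition reads $\mathsf Cc=i\Gamma_zd$. The first sum is $\Pi_-\psi$ and the second is $\Pi_+\psi$. Therefore
\[
\|\Pi_-\psi\|^2=2\pi\,c^*\Gamma_wc,\qquad\|\psi\|^2=2\pi(c^*\Gamma_wc+d^*\Gamma_zd)=2\pi\,c^*\Gamma c .
\]
So the nonzero eigenvalues of $\mathsf H_u^*\mathsf H_u$ are those of $\Gamma^{-1}\Gamma_w$, and \eqref{finite} equals $F_{m(i)}(u)+o(1)$. \qed

\appendix
\section{Ratios of characteristic polynomials}

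Let $\varpi=\sum_{j\in\Lambda}\varpi_j\delta_j$ with all $\varpi_j>0$. Give an $n$-element set $S\subset\Lambda$ the weight $\prod_{j\in S}\varpi_j\prod_{j<l\in S}(j-l)^2$. Let $Z_n$ be the total weight and $\E_n$ the normalized expectation, and put $\chi(z)=\prod_{j\in S}(z-j)$. Let $\pi_n$ be the monic orthogonal polynomials of $\varpi$, and set
\[
h_n=\int\pi_n^2\,d\varpi,\qquad c_n(z)=\int\frac{\pi_n(t)}{z-t}\,\varpi(dt).
\]

\begin{theorem}[\cite{SF,BDS,BS,BOS}]\label{op}
Let $1\le n<|\Lambda|$. For distinct nonreal points,
\begin{align*}
h_{n-1}\,\E_n\frac{\chi(z)}{\chi(w)}&=\pi_n(z)c_{n-1}(w)-\pi_{n-1}(z)c_n(w),\\
h_{n-1}(z-w)\frac{Z_{n-1}}{Z_n}\,\E_{n-1}[\chi(z)\chi(w)]&=\pi_n(z)\pi_{n-1}(w)-\pi_{n-1}(z)\pi_n(w),\\
h_{n-1}(w-z)\frac{Z_{n+1}}{Z_n}\,\E_{n+1}\frac1{\chi(z)\chi(w)}&=c_n(z)c_{n-1}(w)-c_{n-1}(z)c_n(w).
\end{align*}
Moreover, for every $N\ge1$,
\[
\det\Big[\frac1{z_i-w_j}\Big]\ \E_n\prod_{i=1}^N\frac{\chi(z_i)}{\chi(w_i)}=\det\Big[\frac1{z_i-w_j}\,\E_n\frac{\chi(z_i)}{\chi(w_j)}\Big].
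\]
\end{theorem}

The last identity is proved for general measures in \cite{BOS}. Statements for measures of infinite support pass to finite support by continuity, since $Z_n>0$.

\section{A correlation inequality}

The following is a version of the inequalities of Ginibre \cite{Gi} and Fr\"ohlich and Park \cite{FP}. Let $\lambda$ be the Poisson measure in \eqref{coulomb}, a product of two such measures, or counting measure on $\Z^\Lambda$. For a nonnegative quadratic form $Q$, put $Z_Q(g)=\int e^{-Q(\rho-g)/2}\lambda(d\rho)$. For counting measure we require $Q$ to be positive definite.

\begin{lemma}\label{ginibre}
Suppose that $Q'$ is $Q$ plus a countable sum of squares of linear functionals, where the value $+\infty$ is allowed. Then $Z_{Q'}(g)/Z_{Q'}(0)\le Z_Q(g)/Z_Q(0)$.
\end{lemma}

All comparisons $Q\le Q'$ used above are of this kind, since the forms are separable.

\begin{proof}
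By monotone convergence, it suffices to differentiate along $Q_\epsilon=Q+\epsilon l^2$ for one functional $l$. Put $\psi(\nu)=l(\nu-g)e^{-Q_\epsilon(\nu-g)/4}$. By the parallelogram law,
\[
\frac d{d\epsilon}\frac{Z_{Q_\epsilon}(g)}{Z_{Q_\epsilon}(0)}=-\frac1{2Z_{Q_\epsilon}(0)^2}\iint\psi(\rho+\rho')\psi(\rho-\rho')\,\lambda(d\rho)\lambda(d\rho').
\]
In the Poisson case, condition on the positions and absolute values of the charges in the union of $\rho$ and $\rho'$. Then $\rho+\rho'$ and $\rho-\rho'$ are independent and identically distributed. For counting measure, split the sum according to $\rho+\rho'$ modulo $2$. In both cases the double integral is a positive combination of squares.
\end{proof}

\end{document}
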